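\documentclass{amsart}
\usepackage{amssymb,a4wide,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\es}{\mathrm{es}}
\DeclareMathOperator{\Sp}{Sp}
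\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sing}{SS}

\begin{document}
\title{Moments of zeta functions of spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Conrey--Farmer--Keating--Rubinstein--Snaith formula, with a power saving, for the zeta functions of spectral curves of twisted Higgs bundles. The rank, the genus of the base curve and the order of the moment are arbitrary, and the ground field is any finite field whose characteristic is large in terms of these three numbers.
The main step is a vanishing theorem, in a linear range of degrees, for the cohomology of symplectic local systems on the Hitchin base.
\end{abstract}

\maketitle

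\section{Introduction}
In this paper we compute the moments of the zeta functions of the spectral curves in a Hitchin system over a fixed finite field.
Our starting point is the count of twisted Higgs bundles by Mozgovoy and Schiffmann \cite{MS}. That count is a first moment over the Hitchin base, and it is obtained from Serre duality and the linearity of the space of Higgs fields. Higher moments have no such linear structure. We treat them by degenerating the spectral curves and using weights.

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a field $\bF_q$ of characteristic $p$. Let $D$ be a divisor on $X$ of large degree $l$, and let $n\ge2$. A $D$-twisted Higgs bundle of rank $n$ has a characteristic polynomial
\[f_a=x^n+a_1x^{n-1}+\dots+a_n,\qquad a\in A_D=\bigoplus_{k=1}^nH^0(X,\cO(kD)),\]
which defines the spectral curve $C_a$ in the total space of $\cO(D)$. Let $U_D\subset A_D$ be the open set where $C_a$ is smooth. For $a\in U_D(\bF_q)$, the quotient of zeta functions
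\[L_a(u)=Z_{C_a}(u)/Z_X(u)\]
is a polynomial of degree $2\gamma$, where $\gamma=(n-1)(g-1)+\binom n2l$. There are $L_a(1)\,|\Pic^0(X)|$ Higgs bundles of each degree over $a$, and the whole polynomial $L_a$ is obtained by counting Higgs bundles together with a section.

The total number of semistable Higgs bundles was computed by Schiffmann \cite{Sch} for the canonical twist and in \cite{MS} for larger twists. The formulas were simplified by Mellit \cite{Mel} and by Mozgovoy and O'Gorman \cite{MO}. To describe how $L_a$ is distributed over the base one needs its higher moments, and the hard case is the critical circle $|u|=q^{-1/2}$. We put
\[M_D(z)=\frac1{|U_D(\bF_q)|}\sum_{a\in U_D(\bF_q)}\prod_{i=1}^rz_i^{-\gamma}L_a(q^{-1/2}z_i),\qquad z=(z_1,\dots,z_r).\]
The polynomial $L_a$ is the product, over the closed points $v\in X$, of the factors
\begin{equation}\label{eq:local}
L_v(a,u)=(1-u^{\deg v})\prod_F(1-u^{\deg v\cdot\deg F})^{-1},
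\end{equation}
where $F$ runs through the distinct irreducible factors of $f_a$ modulo $v$. Let $\bE_v$ be the average over those classes of $a$ modulo $v^2$ for which $C_a$ is smooth over $v$, and define
\[Q(z)=\prod_v\bE_v\Bigl[\prod_{i=1}^rL_v(a,q^{-1/2}z_i)\Bigr],\qquad Q^*(z)=Q(z)\prod_{i\le j}(1-z_iz_j).\]
The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} (see \cite{AK} for function fields) makes the following prediction, in which the poles of the individual terms cancel.

\begin{conjecture}\label{conj}
For fixed $X,n,r$ there is $\delta>0$ such that, as $l\to\infty$,
\begin{equation}\label{eq:main}
M_D(z)=\sum_{\eta\in\{\pm1\}^r}Q(z_1^{\eta_1},\dots,z_r^{\eta_r})\prod_{i=1}^rz_i^{-\eta_i\gamma}+O(q^{-\delta l}),\qquad |z_1|=\dots=|z_r|=1.
\end{equation}
\end{conjecture}

For quadratic extensions of $\bF_q(t)$, with $q$ large in terms of $r$, the analogous statement was proved by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}. Like the work of Ellenberg, Venkatesh and Westerland \cite{EVW}, their proof rests on homological stability for braid groups and on a comparison with characteristic zero. For $n\ge3$ the branch points of a spectral curve cannot be moved independently, so $U_D$ is neither a configuration space nor a Hurwitz space. We know of no earlier proof of \eqref{eq:main} with $n\ge3$ and $r$ arbitrary.

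\begin{theorem}\label{th:moments}
For all $g\ge0$, $n\ge2$ and $r\ge1$ there are $p_0,l_0$ and $\delta>0$ such that \eqref{eq:main} holds for every curve $X$ of genus $g$ over a finite field of characteristic $p\ge p_0$ and every divisor $D$ of degree $l\ge l_0$. The implied constant depends only on $g,n,r$.
\end{theorem}

Prime fields are allowed. We do not prove the conjecture in small characteristic, and we do not make $p_0$ explicit. At the central point we obtain

\begin{corollary}\label{cor:central}
Under the same assumptions, the average of $L_a(q^{-1/2})^r$ over $U_D(\bF_q)$ is $R(\gamma)+O(q^{-\delta l})$. Here $R$ is a polynomial, independent of $D$, of degree $r(r+1)/2$ and with leading coefficient
\[Q^*(1,\dots,1)\prod_{i=1}^r\frac1{(2i-1)!!}>0.\]
\end{corollary}

Let $V$ be the local system on $U_D$ whose fiber is the orthogonal complement of $H^1(X)$ in $H^1(C_a)$, twisted to have weight $0$. A partition $\la$ with at most $\gamma$ rows gives an irreducible representation of $\Sp_{2\gamma}$, hence a local system $V_\la$. As in \cite{BDPW}, the moments are combinations of Frobenius traces on the cohomology of the $V_\la$. Partitions that are small compared with $l$ can be treated by a sieve. The others are the subject of our main result.

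\begin{theorem}\label{th:van}
For all $g\ge0$, $n\ge2$ and $\eps>0$ there are $p_0,l_0$ and $\delta>0$ with the following property. Let $X$ be a curve of genus $g$ over $\overline\bF_p$, where $p\ge p_0$, and let $\deg D=l\ge l_0$. If $\la$ has at least $\eps l$ rows, then
\[H^j(U_D,V_\la)=0\qquad\text{for all }j\le\delta l.\]
\end{theorem}

The proof takes place in characteristic $p$ and uses no homological stability theorem. By a Lefschetz theorem, a class of low degree is detected on a projective family of curves almost all of whose genus is concentrated in singular points of one fixed type. We call these points bubbles. A class of degree $j$ has positive local degree at no more than $j$ bubbles. Letting the other bubbles collide in pairs, we show that the class is invariant under a very large symplectic subgroup, whereas $V_\la$ has no such invariants. Weights are used to combine the conditions that come from different collisions.

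Sections \ref{sec:curves} and \ref{sec:bubbles} contain the local results. Theorem \ref{th:van} is proved in section \ref{sec:van}, and Theorem \ref{th:moments} is deduced from it in section \ref{sec:count}.

\section{Spectral curves}\label{sec:curves}
Throughout the paper $p>n$ and $l$ is large in terms of $g$ and $n$. We use \'etale cohomology with coefficients in $\overline\bQ_2$. We write $A=A_D$, $U=U_D$ and $\Delta=A\setminus U$. The group $\bG_m$ acts on $A$ with weight $k$ on $a_k$, and $V$ is equivariant. For a given $r$ we put
\[\bV=\bigl({\textstyle\bigwedge^\bullet}V\bigr)^{\otimes r}.\]
If $\la$ has at most $r$ columns, then $V_\la$ is a direct summand of $\bV$ as a representation of $\Sp(V)$. We identify the Lie algebra of $\Sp(V)$ with $\Sym^2V$.

\subsection{The discriminant}
By Riemann--Roch, the restriction of $a_k$ to an effective divisor of degree at most $kl-2g+1$ can be prescribed arbitrarily. We use this without further comment.

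The discriminant $\disc(a)$ of $f_a$ is a section of $\cO(n(n-1)D)$. Its order at $w\in X$ is the length of $\cO_{C_a}/(\partial_xf_a)$ over $w$. In particular $\ord_w\disc(a)\ge2$ if $C_a$ is singular over $w$. Let $\nu(a)$ be the sum of the orders of the multiple zeros of $\disc(a)$, with $\nu(a)=\infty$ if $\disc(a)=0$.

\begin{lemma}\label{lm:disc}
We have
\begin{enumerate}
\item The set of $a$ such that $C_a$ is not integral has codimension at least $l$.
\item The universal curve over $A$ is smooth, and so is the scheme of singular points of its fibers. The set $\Delta$ is an irreducible hypersurface whose generic member is an integral curve with one node.
\item If $e\le l-2g$, the set $\{\nu(a)\ge e\}$ has codimension at least $e/2n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The products of polynomials of degrees $n_1$ and $n_2$ have codimension $n_1n_2l$.

(2) Both schemes are affine bundles over the total space of $\cO(D)$, defined by one and by three affine-linear conditions on $a$. The second has dimension $\dim A-1$. Its general point is a node, since in local coordinates $t,x$ the coefficients of $t^2$ and $tx$ are free. Two distinct singular points impose six conditions and depend on at most four parameters. The claim follows from this and (1).

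(3) Fix $w\in X$ and $i\ge2$. The condition $\ord_w\disc(a)\ge i$ has codimension at least $2$ in the space of $a$ modulo $w^i$, because the discriminant is a reduced polynomial. It also has codimension at least $i/(n-1)$. Indeed, $\disc(a)$ is, up to a unit, the product of the $n-1$ critical values of $f_a$. So for fixed $a_1,\dots,a_{n-1}$ there are finitely many possibilities for the first $\lceil i/(n-1)\rceil$ Taylor coefficients of $a_n$. Letting $w$ move, we are left with codimension at least $\max(2,\frac i{n-1})-1\ge i/2n$.

If $\nu(a)\ge e$, there are distinct points $w$ and integers $2\le i_w\le\ord_w\disc(a)$ with $e\le\sum i_w\le e+1$. The conditions at these points are independent, which proves (3).
\end{proof}

\subsection{Vanishing cycles}\label{sec:vc}
Let $\Omega$ be an algebraically closed extension of the ground field and let $a\in A(\Omega)$ be such that $C_a$ is integral. Let $B$ be the henselization of $A_\Omega$ at $a$ and let $\Gamma=\pi_1(B\setminus\Delta)$. We call $w\in X(\Omega)$ \emph{singular} if $C_a$ is singular over $w$. For such $w$, let $T_w$ be the sum of the Tjurina algebras of the singular points over $w$, and let $\Delta_w\subset B$ be the part of $\Delta$ that comes from these points.

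A \emph{model} at $w$ is a family of spectral curves over $\bP^1$, with a smooth pointed base $(S_w,0)$, such that
\begin{itemize}
\item the central curve is integral and its singularities are exactly those of $C_a$ over $w$;
\item the family is a miniversal deformation of these singularities, so that $T_0S_w=T_w$.
\end{itemize}
To construct one, take a Hitchin base over $\bP^1$ of large degree, a general member having the same high jet as $a$ at one point, and a slice through this member.

By versality and approximation \cite{Elk}, there is a map $\pi_w:B\to S_w$ that induces the germ of our family at the singular points over $w$. If this germ is a trivial deformation over some closed subscheme of $B$, then $\pi_w$ can be chosen to be constant on that subscheme.

\begin{lemma}\label{lm:vc}
Let $N_w\subset V$ be the span of the vanishing cycles of $\Delta_w$. There is an orthogonal decomposition of $\Gamma$-modules
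\[V=V_0\oplus\bigoplus_wV_w\]
such that $V_0$ is trivial, $N_w\subset V_w$, and the pullback under $\pi_w$ of the local system $V$ of a model is the sum of $V_w$ and a trivial local system.

If $C_a$ has only one singular point over $w$, then the Lie algebra of the Zariski closure of $\Gamma$ in $\Sp(V)$ contains $\Sym^2N_w$.
\end{lemma}
\begin{proof}
Let $C$ be the geometric generic fiber over $B$. As $C_a$ is irreducible, we have an exact sequence
\[0\to H^1(C_a)\to H^1(C)\to\bigoplus_w\Phi_w\to0.\]
Since the singularities are isolated, the vanishing cohomology $\Phi_w$ depends only on the germ of the family over $w$ and commutes with base change \cite{Org}. In particular it is unramified outside $\Delta_w$. By duality $\bigoplus\Phi_w^\vee$ embeds into $V$.

By purity of the branch locus, $\Gamma$ is topologically generated by the inertia groups at the generic points of $\Delta$. By Lemma \ref{lm:disc}(2) and the Picard--Lefschetz formula \cite{SGA7}, an inertia element along $\Delta_w$ acts by a transvection $v\mapsto v+c\langle v,\vartheta\rangle\vartheta$. Here $c$ and the vanishing cycle $0\ne\vartheta\in\Phi_w^\vee$ are determined by the germ. The local invariant cycle theorem \cite[6.2.9]{BBD} gives $H^1(C)^\Gamma=H^1(C_a)$, and therefore $N_w=\Phi_w^\vee$.

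Thus the spaces $N_w$ are linearly independent. They are mutually orthogonal, since the inertia along $\Delta_w$ fixes $N_{w'}$ for $w'\ne w$. By Witt's theorem we can choose mutually orthogonal minimal nondegenerate subspaces $V_w\supset N_w$, and we let $V_0$ be their orthogonal complement. The form on $N_w$ can be read off from the action of $\Gamma$, so it is the same in the model. The identity of $N_w$ extends to an isometric embedding of $V_w$ into the space $V$ of the model. This embedding intertwines the transvections, which proves the first claim.

If there is one singular point over $w$, then $\Delta_w$ is the image of a smooth germ and is irreducible. Its vanishing cycles then form one $\Gamma$-orbit up to scalars. Join two of them if they are not orthogonal. The span of a connected component of this graph is $\Gamma$-stable, so it equals $N_w$. The Lie algebra contains every $\vartheta^2$. Along a shortest path $\vartheta_0,\vartheta_1,\dots$, the bracket $[\vartheta_0\vartheta_i,\vartheta_{i+1}^2]$ is a nonzero multiple of $\vartheta_0\vartheta_{i+1}$. Hence the Lie algebra contains $\Sym^2N_w$.
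\end{proof}

Accordingly, we have $\bV=\bV_0\otimes\bigotimes_w\bV_w$ on $B\setminus\Delta$.

\subsection{Weights and singular support}\label{sec:weights}
Our references for weights are \cite{Del,BBD}. Over a field such as $\Omega$, weights are defined by spreading out to a base of finite type over a finite field.

Let $Y$ be a smooth variety, $\jmath$ the inclusion of the complement of a hypersurface, and $E$ a self-dual local system on this complement, pure of weight $0$. Put $K(E)=R\jmath_*E$. Then $K(E)[\dim Y]$ is perverse, and we denote the graded pieces of its weight filtration by $K_\om(E)[\dim Y]$, where $K_\om(E)$ is pure of weight $\om\ge0$. These complexes are concentrated in degrees $\ge0$, and
\[\cH^0K_0(E)=\jmath_*E,\qquad \cH^0K_\om(E)=0\quad(\om>0).\]

By Gabber's theorem \cite[5.1.2, 5.1.3]{BB}, this weight filtration is the Jantzen filtration. The latter is built from an equation of the hypersurface using only $\jmath_!$, $R\jmath_*$, tensor products with fixed local systems, and perverse kernels and images. These operations commute with strict henselization (see \cite{Gab} for the perverse $t$-structure in that setting). Consequently:
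\begin{enumerate}
\item[(W)] A morphism between two such local systems which is defined only over a strict henselization of $Y$ induces, additively and functorially, morphisms of the complexes $K_\om$ over this henselization.
\end{enumerate}

Let $\sing(E)\subset T^*Y$ be the singular support of $\jmath_!\bar E$, where $\bar E$ is the residual local system of a lattice in $E$. We use the following results of Beilinson and Saito \cite{Bei,Sa1,Sa2}; see \cite{Bar} for adic coefficients.
\begin{enumerate}
\item[(S1)] The set $\sing(E)$ is \'etale local and depends only on the Jordan--H\"older factors of $\bar E$. It is compatible with smooth pullbacks and with external products.
\item[(S2)] Let $\rho:\tilde Y\to Y$ be a log resolution of the hypersurface such that $E$ is tame along the boundary. If $\theta\in\sing(E)$ is a covector at $y$, then at some point of $\rho^{-1}(y)$ the covector $\rho^*\theta$ is conormal to the boundary stratum through that point.
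\item[(S3)] Let $\pi:Y'\to Y$ be a map of smooth varieties such that $d\pi^*$ kills no nonzero element of $\sing(E)$. Then $\pi^*$ and $\pi^!$ agree, up to the usual shift and twist, on $\jmath_!E$, on $K(E)$ and on their perverse subquotients.
\end{enumerate}
In the situation of (S3), the shifted functor $\pi^*$ preserves perversity and purity of these objects and commutes with duality. Therefore $\pi^*K(E)=K(\pi^*E)$ as filtered complexes.

\section{Spectral curves with bubbles}\label{sec:bubbles}
Fix a large integer $m$, and put $\mu_0=(n-1)(nm-1)$ and $\kappa=2\mu_0+1$. Let $t$ be a local parameter at $w$. We say that $a$ has a \emph{bubble} at $w$ if
\[a_k=t^{km}b_k,\qquad k=1,\dots,n,\]
where the $b_k$ are regular at $w$ and $f_b$ has distinct roots at $w$. Then $C_a$ has a single point over $w$, with $n$ smooth branches and $\delta$-invariant $m\binom n2$. For $p>nm$ its Milnor number is $\mu_0$. Let $T_w^\es\subset T_w$ be the image of the deformations in which each $a_k$ remains divisible by $t^{km}$. Let $J$ be the affine space of tuples $(b_k)$ modulo $t^\kappa$.

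The space $A$ is too small to be versal at many bubbles at once. The next lemma says that, for a general bubble, the directions $T_w^\es$ are not needed.

\begin{lemma}\label{lm:good}
Assume that $p$ is large in terms of $n$ and $m$. For every $r$ there is a dense open subset $J^\circ\subset J$, stable under changes of the parameter $t$ and of the trivialization of $\cO(D)$, with the following property. If $a$ has a bubble at $w$ and the jet of $b$ lies in $J^\circ$, then there is a model at $w$ such that
\begin{enumerate}
\item $N_w$ has dimension $\mu_0$ and its radical has dimension $n-1$;
\item the cohomology sheaves of all $K_\om(\bV)$ are lisse on a smooth subvariety $Z_w\subset S_w$ through $0$ with tangent space $T_w^\es$;
\item the fiber of $\sing(\bV)$ at $0\in S_w$ annihilates $T_w^\es$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A_1$ be the Hitchin base of $\bP^1$ of degree $m+\kappa$, regarded over $\bZ$. Let $Z\subset A_1$ be the linear subspace where $t^{km}$ divides $a_k$ for all $k$.

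Over $\bQ$, choose a log resolution $\rho$ of the discriminant hypersurface of $A_1$ for which $\rho^{-1}(Z)$ is a union of boundary components. By generic smoothness, the strata contained in $\rho^{-1}(Z)$ are smooth over a dense open subset $Z^\circ\subset Z$. These data spread out over $\bZ[1/M]$ for some even $M$ depending only on $n,m$. The local system $V$ is defined over $\bZ[1/M]$, so by Abhyankar's lemma it is tame along the boundary in every characteristic $p\nmid M$. By (S2), the set $\sing(\bV)$ is conormal to $Z$ at all points of $Z^\circ$.

Now work over $\bF_p$. Shrink $Z^\circ$ so that the cohomology sheaves of all $K_\om(\bV)$ are lisse on it, and so that its members are integral curves whose only singularity is a bubble at $t=0$. The map $Z\to J$ is a linear surjection. We let $J^\circ$ be the saturation of the image of $Z^\circ$ under changes of parameter and trivialization.

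Let $a,w$ be as in the statement. In suitable coordinates $f_a\equiv f_z$ modulo $t^\kappa$ for some $z\in Z^\circ$. Let $\mathfrak m=(t,x)$ and let $\mathfrak j$ be the Jacobian ideal of $f_z$. Since $\mathfrak m^{\mu_0}\subset\mathfrak j$, we have $f_a-f_z\in\mathfrak m\,\mathfrak j^2$. By Tougeron's lemma, $f_a$ and $f_z$ differ by a change of coordinates which is the identity modulo $\mathfrak m\,\mathfrak j$. It identifies the Tjurina algebras together with their subspaces $T^\es_w$.

The family $A_1$ is versal at $z$, and $Z$ maps onto $T_w^\es$. Choose an affine subspace $Z_w\subset Z$ through $z$ that maps isomorphically onto $T_w^\es$, enlarge it to a miniversal slice $S_w$, and shrink both around $z$. This gives a model satisfying (2).

In this model $N_w^\perp=H^1(C_z)$. This space has codimension $2m\binom n2-(n-1)=\mu_0$. Its radical is the kernel of the pullback to the normalization, which has dimension $n-1$. This proves (1).

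Finally, let $\pi:(A_1,z)\to(S_w,z)$ be a classifying map; it is smooth. By Lemma \ref{lm:vc}, the local systems $\bV$ and $\pi^*\bV$ are isomorphic over the henselization. Hence their residual systems have the same Jordan--H\"older factors over an \'etale neighborhood of $z$. By (S1), the map $d\pi^*$ sends the fiber of $\sing(\bV|_{S_w})$ into the conormal space of $Z$. This is (3).
\end{proof}

Bubbles as in Lemma \ref{lm:good} will be called \emph{good}, and for them we always use the model of the lemma. Let $C_a$ be integral and let $G$ be a set of points at which $a$ has good bubbles. We call $(a,G)$ \emph{admissible} if
\[m|G|+\sum_{w\notin G\text{ singular}}\ord_w\disc(a)\le l-2g.\]

\begin{proposition}\label{pr:product}
Let $(a,G)$ be admissible, and choose any maps $\pi_w$ as in \S\ref{sec:vc}. Then
\begin{enumerate}
\item The map $T_aA\to\bigoplus_{w\in G}T_w/T_w^\es\oplus\bigoplus_{w\notin G}T_w$ is surjective.
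\item Over $B$ there is an isomorphism
\[\bigoplus_\om K_\om(\bV)\simeq\bV_0\otimes\bigotimes_wF_w,\]
compatible with the actions of the algebras $\End_\Gamma(\bV_w)$. Here $F_w$ is a direct summand of $\pi_w^*\bigoplus_\om K_\om(\bV)$. It is concentrated in degrees $\ge0$, it equals $\bV_w$ outside $\Delta_w$, and $\cH^0(F_w)_a=\bV_w^\Gamma$.
\end{enumerate}
\end{proposition}
\begin{proof}
The target in (1) is a quotient of the space of jets of the $a_k$, taken to order $km$ at $w\in G$ and to order $\ord_w\disc(a)$ at the singular $w\notin G$. By admissibility these jets can be prescribed.

On $\prod_wS_w$ we have $K(\boxtimes\bV)=\boxtimes K(\bV)$, and the weight filtration is the product filtration. By (1), (S1) and Lemma \ref{lm:good}(3), the map $(\pi_w)$ satisfies the assumption of (S3) on an \'etale neighborhood of $a$, and so does each $\pi_w$. Therefore
\[K\Bigl(\bigotimes_w\pi_w^*\bV\Bigr)=\bigotimes_w\pi_w^*K(\bV)\]
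as filtered complexes. By Lemma \ref{lm:vc}, the system $\bV_w$ is a direct summand of $\pi_w^*\bV$ over $B$. Using (W), we pass to these summands and take graded pieces.
\end{proof}

\section{Vanishing of cohomology}\label{sec:van}
In this section we prove Theorem \ref{th:van}. We may assume $\eps\le1$. We fix $\la$ and choose $r$ such that $V_\la$ is a summand of $\bV$. None of the constants will depend on $r$. All varieties are over $\overline\bF_p$, and we descend them to finite fields when speaking of weights.

\subsection{A projective family}\label{sec:family}
Choose a finite map $\varphi:X\to\bP^1$ of degree $h\le2g+1$; it is separable for $p>h$. Let $\cD$ be the part of its Galois closure that lies over a dense open subset of $\bA^1$ where $\varphi$ is \'etale. Write $x\mapsto\bar x$ for the map $\cD\to\bA^1$. The points of $\varphi^{-1}(\bar x)$ are the $\sigma(x)$, where $\sigma$ runs through the $h$ maps $\cD\to X$ over $\bP^1$. The Galois group permutes these maps transitively.

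Fix $m\ge8n/\eps$ and assume that Lemma \ref{lm:good} applies. Choose an integer $P$ such that
\[D'=D-mP\varphi^*(\infty)\quad\text{has degree}\quad l'=l-mhP\in\Bigl[\frac{\eps l}{8n^2},\frac{\eps l}{4n^2}\Bigr].\]
Put $d=\lfloor\delta l\rfloor$. If $\delta$ is small and $l$ is large, both in terms of $g,n,\eps$, then $P\ge4d+2$ and
\begin{gather}
(2n+\kappa)(d+1)+mhn^2(3d+2)\le l'-2g,\label{eq:room}\\
2ng+n^2(l'+4mhd)+2nl/m<\eps l.\label{eq:rows}
\end{gather}

\begin{lemma}\label{lm:cone}
There is a closed $\bG_m$-stable subset $Y\subset A_{D'}$ of dimension $d+1$, defined by $\dim A_{D'}-d-1$ equations, such that every nonzero $b\in Y$ has the following properties:
\begin{enumerate}
\item $b_1\ne0$, the curve $C_b$ is integral, and $\nu(b)<2n(d+1)$;
\item the jet of $b$ lies in $J^\circ$ at all but finitely many points of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each condition fails on a $\bG_m$-stable set of codimension at least $d+1$. For (1) this follows from Lemma \ref{lm:disc} and \eqref{eq:room}. If (2) fails, then the jet of $b$ lies outside $J^\circ$ at every point, and the jets at $d+1$ given points are independent by \eqref{eq:room}. Now choose homogeneous equations one after another. Require each of them not to vanish on any positive-dimensional component of the set defined so far, or of its intersection with the closure of the bad set.
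\end{proof}

The quotient $\Lambda=(Y\setminus0)/\bG_m$ is projective of dimension $d$. For $x=(x_1,\dots,x_P)\in\cD^P$ we have the equivariant linear embedding
\[\iota_x:A_{D'}\to A,\qquad \iota_x(b)_k=b_k\prod_{i=1}^P(\varphi-\bar x_i)^{km}.\]
The group $\bG_m$ acts freely on $A^\circ=\{a_1\ne0\}$, and we obtain a morphism
\[\iota:\cD^P\times\Lambda\to A^\circ/\bG_m.\]
It is invariant under permutations of the $x_i$ and under the Galois group acting on each $x_i$. When speaking of stalks we tacitly lift points from $A^\circ/\bG_m$ to $A^\circ$.

Let $b\in Y\setminus 0$ and $a=\iota_x(b)$. The curve $C_a$ is birational to $C_b$, so it is integral, and
\[\disc(a)=\disc(b)\prod_i(\varphi-\bar x_i)^{mn(n-1)}.\]
Call an index $i$ \emph{good} for $(x,b)$ if $\bar x_i$ differs from the other $\bar x_k$ and the jet of $b$ lies in $J^\circ$ at all points of $\varphi^{-1}(\bar x_i)$. In this case $a$ has good bubbles at these points. For a set $I$ of good indices, let $G_I$ be the union of the fibers $\varphi^{-1}(\bar x_i)$, $i\in I$. The sum of $\ord_w\disc(a)$ over the singular $w\notin G_I$ is at most $\nu(b)+mhn^2(P-|I|)$. Hence, by \eqref{eq:room},
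\begin{equation}\label{eq:adm}
(a,G_I)\text{ is admissible if }|I|\ge P-3d-2.
\end{equation}

\subsection{Leading terms}\label{sec:leading}
Suppose that $H^j(U,V_\la)\ne0$ for some $j\le d$. Then, for some $\om$, the complex $K=K_\om(V_\la)$ on $A$ has nonzero cohomology in a degree $\le d$. From now on $j$ denotes the least such degree.

The complex $K$ is equivariant and $\bG_m$ contracts $A$ to the origin. Hence $H^j(A,K)$ is the stalk of $\cH^jK$ at $0$, and it is pure of weight $\om+j$. The complement of $A^\circ$ has codimension $l+1-g>d+1$, so by perversity $H^i(A^\circ,K)=H^i(A,K)$ for $i\le j$. The Gysin sequence and the minimality of $j$ give
\[H^j(A^\circ/\bG_m,K)=H^j(A,K).\]
We fix a nonzero element $\alpha$ of this space and put $\cF=\iota^*K$.

\begin{lemma}\label{lm:lef}
For every geometric point $x$ of $\cD^P$, the image of $\alpha$ in $H^j(\Lambda_x,\cF)$ is nonzero.
\end{lemma}
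\begin{proof}
The cone $Y_x=\iota_x(Y)$ is defined in $A$ by $\dim A-d-1$ equations. Therefore $K|_{Y_x}[d+1]$ lies in ${}^pD^{\ge0}$ \cite[4.1.10]{BBD}, and its cohomology with support at the origin vanishes in negative degrees. It follows that $H^j(A,K)=H^j(Y_x,K)$ injects into $H^j(Y_x\setminus0,K)$.
\end{proof}

Let $c(x)$ be the least integer $c$ such that $\alpha$ maps to zero in $H^j(\Lambda_x,\tau_{>c}\cF)$, where $\tau$ is the ordinary truncation. Then $0\le c(x)\le j$. By proper base change, $c(x)$ cannot decrease under specialization.

Consider the irreducible subvarieties
\[\cD_s=\{x_1=x_2,\ \dots,\ x_{2s-1}=x_{2s}\}\subset\cD^P.\]
There is $s\le j$ such that $c(x)$ has the same value $c$ at the generic points of $\cD_s$ and $\cD_{s+1}$. By symmetry, it has this value at the generic point of every divisor
\begin{equation}\label{eq:div}
\{x_k=\mathsf g\,x_i\}\subset\cD_s,\qquad i,k>2s,\quad i\ne k,
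\end{equation}
where $\mathsf g$ is in the Galois group. We fix this $s$ and a geometric generic point $x$ of $\cD_s$, and we put $\cH=\cH^c(\cF)$.

The sheaf $\cH$ has weights $\le\om+c$. For a subquotient $\cK$ of $\cH|_{\Lambda_x}$, defined over a finitely generated field, let
\[H_\tp(\cK)=\operatorname{gr}^W_{\om+j}H^{j-c}(\Lambda_x,\cK).\]
Since $\Lambda$ is proper, this is a quotient of $H^{j-c}(\Lambda_x,\cK)$, and $H^{j-c-1}(\Lambda_x,\cK)$ has weights $<\om+j$. Hence \emph{the functor $H_\tp$ is left exact}.

The image of $\alpha$ in $H^j(\Lambda_x,\tau_{\ge c}\cF)$ is nonzero. It lies in the image of a pure module of weight $\om+j$, so it remains nonzero modulo lower weights. It lifts to $H^{j-c}(\Lambda_x,\cH)$, and two lifts differ by an element coming from $H^{j-1}(\Lambda_x,\tau_{>c}\cF)$, which has lower weights. We thus obtain a well-defined element
\[0\ne\beta\in H_\tp(\cH).\]

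\begin{lemma}\label{lm:kill}
Let $\psi:\cH\to\cH'$ be a surjection of sheaves on $\cD_s\times\Lambda$, defined over a finite field. If $\cH'$ vanishes over the generic point of one of the divisors \eqref{eq:div}, then $\beta\in H_\tp(\ker\psi)$.
\end{lemma}
\begin{proof}
Let $T$ be the strict henselization of $\cD_s$ at the generic point of the divisor. Since $c(\cdot)$ has the value $c$ at this point, proper base change shows that $\alpha$ lifts to $H^j(T\times\Lambda,\tau_{\le c}\cF)$. Thus $\beta$ comes from $H^{j-c}(T\times\Lambda,\cH)$. Again by proper base change, $H^*(T\times\Lambda,\cH')=0$. Hence $\psi(\beta)=0$, and we apply left exactness.
\end{proof}

\subsection{Collisions}\label{sec:coll}
Let $y=(x,b)$ be any geometric point of $\Lambda_x$. Let $I$ be its set of good indices, and let $a=\iota_x(b)$. If $i>2s$ is not good, then by Lemma \ref{lm:cone}(2) the point $x_i$ is algebraic over the field of definition of the point $b\in\Lambda$. This field has transcendence degree at most $d$, while the $x_i$ with $i>2s$ are algebraically independent. Therefore
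\[|I|\ge P-2s-d\ge P-3d.\]
By \eqref{eq:adm} and Proposition \ref{pr:product}, the stalk $\cH_y$ is contained in the part of degree $c$ of
\[\bV_0\otimes\bigotimes_w\cH^\bullet(F_w)_a.\]
We decompose $\xi\in\cH_y$ in this space as $\xi=\sum_{I'\subset I}\xi_{I'}$. Here $\xi_{I'}$ collects the terms for which $I'$ is exactly the set of those $i\in I$ such that all factors with $w\in\varphi^{-1}(\bar x_i)$ have degree $0$. For $w\in G_{I'}$, the $w$-th factor of $\xi_{I'}$ lies in $\bV_w^\Gamma\subset\bV_w$. Since $c\le d$,
\begin{equation}\label{eq:many}
\xi_{I'}=0\quad\text{unless}\quad |I'|\ge P-4d.
\end{equation}

\begin{proposition}\label{pr:coll}
Let $i\ne k$ be in $I$, and let $w\in\varphi^{-1}(\bar x_i)$ and $w'\in\varphi^{-1}(\bar x_k)$. There is a surjection $\psi$ as in Lemma \ref{lm:kill} with the following property. If $\xi\in(\ker\psi)_y$ and $i,k\in I'$, then $\xi_{I'}$ is annihilated by the Lie algebra $\Sym^2(N_w+N_{w'})$, acting on $\bV_w\otimes\bV_{w'}$.
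\end{proposition}
\begin{proof}
Write $w=\sigma(x_i)$ and $w'=\sigma'(x_k)$, and choose $\mathsf g$ with $\sigma'\mathsf g=\sigma$. Forget the coordinates $x_i,x_k$ of $y$, and let $W$ be the closure of the resulting point in the product of the remaining factors of $\cD_s\times\Lambda$. Let $y^\sharp$ be the generic point of $\cD^2\times W$ and let $y^\flat$ be the generic point of its irreducible divisor $\{x_k=\mathsf g\,x_i\}$. Both $y$ and $y^\flat$ are specializations of $y^\sharp$. The bubbles over $\bar x_i$ and $\bar x_k$ are still good at $y^\sharp$. Their spaces $N_w$ at $y^\sharp$ are contained in those at $y$, and they are equal by Lemma \ref{lm:good}(1).

\emph{Construction of $\psi$.} By a \emph{smoothing} we mean a geometric point $a'$ of the strict henselization of $A$ at $\iota(y^\sharp)$ such that $C_{a'}$ is smooth near all the bubbles over $\bar x_i$ and $\bar x_k$. Near a smoothing, $N_w$ and $N_{w'}$ are constant subsystems of $V$. So $\Sym^2(N_w+N_{w'})$ acts on $V_\la$ there, and by (W) it acts on $\cH^c(K)_{a'}$. Let $\cS\subset\cH_{y^\sharp}$ be the subspace of the elements whose cospecialization to every smoothing is annihilated by this Lie algebra.

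This subspace is canonical, and so it is Galois stable after a finite extension of the field of constants. It extends to a lisse subsheaf of $\cH$ on a smooth dense open subset $O\subset\cD^2\times W$. Let $u:O\to\cD_s\times\Lambda$ be the inclusion. We define $\psi$ to be the map of $\cH$ onto its image in $u_*(\cH|_O/\cS)$.

\emph{The map $\psi$ vanishes on the divisor.} Let $y_0$ be a geometric point of $\cD^2\times W$ with $x_k=\mathsf g\,x_i$. Every branch of $\cD^2\times W$ at $y_0$ meets this Cartier divisor in codimension one, so it contains a point over $y^\flat$. Hence every cospecialization $\cH_{y_0}\to\cH_{y^\sharp}$ factors through $\cH_{y^\flat}$. It is enough to show that $\cH_{y^\flat}$ maps into $\cS$.

At $y^\flat$ the point $x_i$ is transcendental over the function field of $W$. Therefore $\disc(b)$ does not vanish on $\varphi^{-1}(\bar x_i)$, and the indices in $I\setminus\{i,k\}$ remain good. By \eqref{eq:adm}, Proposition \ref{pr:product} applies at $y^\flat$. The points $w,w'$ specialize to one point $w_0$, over which the curve has a single singular point. The bubbles at $w$ and $w'$ are the only singular points that specialize to it. So $N_w+N_{w'}\subset N_{w_0}$, and every smoothing lies outside $\Delta_{w_0}$.

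On the factor $F_{w_0}$, the cospecialization from $y^\flat$ to a smoothing is zero in positive degrees, and in degree zero its image consists of monodromy invariants. By Lemma \ref{lm:vc} these are annihilated by $\Sym^2N_{w_0}$. Thus $\cH_{y^\flat}$ maps into $\cS$.

\emph{The kernel of $\psi$ at $y$.} We work over the henselization $B$ at $a$. Keeping $b$ fixed and moving the points $x_e$, $e\in I$, defines a smooth germ in $B$. Indeed $a_1\ne0$, and the functions $m/(\varphi-\bar x_e)$ are linearly independent. Near a singular point $v\in X(\Omega)$, a motion of those $x_e$ with $\bar x_e\ne\varphi(v)$ only changes the trivialization of $\cO(D)$. It therefore induces a trivial deformation over $v$. We choose the maps $\pi_v$, once for all pairs $i,k$, to be constant along these motions.

Put $I_0=I\setminus\{i,k\}$, and let $\Sigma\subset B$ be defined by the conditions
\[\pi_v\in Z_v\quad(v\in G_{I_0}),\qquad \pi_v=0\quad(v\notin G_I).\]
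By \eqref{eq:adm} and Proposition \ref{pr:product}(1) for $G_{I_0}$, the scheme $\Sigma$ is regular and its map to the product of the $S_v$, $v\in G_{\{i,k\}}$, is smooth. It contains the germ obtained by moving $x_i$ and $x_k$, whose generic point lies over $y^\sharp$. Hence the generic point $a'$ of $\Sigma$ is a smoothing.

Consider the cospecialization from $a$ to $a'$. On $F_v$ with $v\notin G_{\{i,k\}}$ it is an isomorphism, by the definition of $\Sigma$ and Lemma \ref{lm:good}(2). On $F_v$ with $v\in G_{\{i,k\}}$ it is zero in positive degrees and is the inclusion $\bV_v^\Gamma\subset\bV_v$ in degree zero. If $\psi(\xi)=0$, we conclude that $\sum_{I'\ni i,k}\xi_{I'}$ is annihilated by $\Sym^2(N_w+N_{w'})$. This Lie algebra does not change the degree of any factor, so it annihilates every term of the sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:van}]
We derive a contradiction from the assumption made in \S\ref{sec:leading}. Among the subsheaves $\cK\subset\cH|_{\Lambda_x}$ with $\beta\in H_\tp(\cK)$, choose one for which the closure of the support is minimal. As $\beta\ne0$, we have $\cK\ne0$. Let $y$ be a geometric generic point of a component of its support.

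Apply Proposition \ref{pr:coll} at $y$ to all choices of $i,k,w,w'$, and let $\cK'$ be the intersection of $\cK$ with the kernels of the resulting maps $\psi$. By Lemma \ref{lm:kill} and left exactness, $\beta\in H_\tp(\cK')$. It remains to show that $\cK'_y=0$, since this contradicts minimality.

Let $\xi\in\cK'_y$, and let $I'$ be such that $\xi_{I'}\ne0$. For $w\in G_{I'}$ choose a complement of the radical in $N_w$, and let $N$ be the sum of these complements. It is a nondegenerate subspace of $V$. The Lie algebras of Proposition \ref{pr:coll} with $i,k\in I'$ generate a Lie algebra containing $\Sym^2N$. So $\xi_{I'}$ is invariant under $\Sp(N)$. By Lemma \ref{lm:good}(1),
\[\dim N=\bigl(n(n-1)m-2(n-1)\bigr)h|I'|.\]
Using $mh|I'|\le l$, \eqref{eq:many} and \eqref{eq:rows}, we find
\[2\gamma-\dim N\le2ng+n^2(l'+4mhd)+2nl/m<\eps l.\]
By the branching rule, restriction from $\Sp_{2e}$ to $\Sp_{2e-2}$ removes at most two rows from a partition. As $\la$ has at least $\eps l$ rows, we obtain $V_\la^{\Sp(N)}=0$.

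Let $\mathsf e:\bV\to V_\la$ be an $\Sp(V)$-equivariant projection. Write $\xi_{I'}$ as a sum of tensors $v\otimes\xi'$, where $v\in\bigotimes_{w\in G_{I'}}\bV_w^\Gamma$ is $\Sp(N)$-invariant and $\xi'$ lies in the product of the other factors. Let $\theta$ be the endomorphism of $\bigotimes_{w\in G_{I'}}\bV_w$ that sends $1$ to $v$ and kills all terms of positive exterior degree. It belongs to $\bigotimes\End_\Gamma(\bV_w)$, and $v\otimes\xi'=\theta(1\otimes\xi')$.

Regarded as an endomorphism of $\bV$, the map $\theta$ has image in $\bV^{\Sp(N)}$. Hence $\mathsf e\theta=0$, and by (W) we get $\mathsf e\,\xi_{I'}=0$. Therefore $\xi=\mathsf e\,\xi=0$.
\end{proof}

\section{Counting spectral curves}\label{sec:count}
We return to a curve $X$ over $\bF_q$. In this section $C$ denotes varying constants that depend only on $g,n,r$, and $q$ and $l$ are large in terms of $g,n,r$. We use the elementary bound $Cq^e$ for the number of effective divisors of degree $e$ on $X$.

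\begin{lemma}\label{lm:betti}
If $\la$ has at most $r$ columns, then $\sum_i\dim H_c^i(U_{\overline\bF_q},V_\la)\le C^l$.
\end{lemma}
\begin{proof}
Let $k_1,\dots,k_r\le\gamma$ be the lengths of the columns of $\la$. Let $Y\to U$ parametrize $r$ effective divisors on $C_a$ of these degrees. This map is smooth and projective, so a shift and twist of $V_\la$ is a direct summand of the direct image of the constant sheaf. It is therefore enough to bound the Betti numbers of $Y$.

By \cite[Th.~12]{Katz}, a closed subscheme of $\bA^N$ defined by $s$ equations of degree $\le e$ has total compactly supported Betti number at most $3(e+2)^{N+s}$. We will show that an affine bundle over $Y$ has a partition into at most $l^C$ such schemes, with $N,s\le Cl$ and $e\le C$.

The direct image of $\cO_{C_a}$ on $X$ is the fixed bundle $\cE=\bigoplus_{i=0}^{n-1}\cO(-iD)$. Its multiplication depends on $a$ through polynomials of bounded degree. The vector fields on the total space of $\cO(D)$ are generated by the Atiyah algebra $\mathcal A$ of $\cO(D)$ and by the vertical translations. Applying them to $f_a$ and reducing modulo $f_a$, we get a map
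\[\Phi_a:\cE_1=(\mathcal A\oplus\cO(D))\otimes\cE\to\cE_2=\cE(nD).\]
It is polynomial in $a$ of bounded degree, and it is surjective if and only if $a\in U$. In that case the Harder--Narasimhan slopes of its kernel are at most $Cl$, and the degree of the kernel is at least $-Cl$, so all its slopes are at least $-Cl$.

Choose a line bundle $\mathcal M$ whose degree is a large constant multiple of $l$, and two sections $s_0,s_1$ of $\mathcal M$ without common zeros. Then the equations
\[\Phi_a\Psi_0=s_0,\qquad \Phi_a\Psi_1=s_1,\qquad \Psi_0,\Psi_1\in\Hom(\cE_2,\cE_1\otimes\mathcal M)\]
define an affine bundle over $U$.

Let $\varphi:X\to\bP^1$ be as in \S\ref{sec:family}. A divisor of degree $k\le\gamma$ on $C_a$ is an ideal of colength $k$ in $\varphi_*\cE$, which is a bundle of bounded rank. A subsheaf of colength $k$ is given by two matrices in Hermite normal form, one over $\bA^1$ and one at infinity. There are at most $l^C$ choices for the degrees of their diagonal entries. Once these are fixed, the subsheaf is an ideal if and only if certain matrices with polynomial entries of degree $\le Cl$ exist. They are unique, and they satisfy equations of bounded degree. This gives the required partition.
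\end{proof}

\begin{lemma}\label{lm:euler}
The function $Q^*$ is holomorphic and bounded by $C$ for $|z_i|\le q^{1/7}$, and $Q^*(1,\dots,1)>0$.
\end{lemma}
\begin{proof}
Put $|v|=q^{\deg v}$ and $u_i=(q^{-1/2}z_i)^{\deg v}$, so that $|u_i|\le|v|^{-5/14}$. By the proof of Lemma \ref{lm:disc}(3), the density $s_v$ of the curves that are singular over $v$ is at most $C|v|^{-2}$. Up to $O(|v|^{-1})$, the factorization type of $f_a$ modulo $v$ is distributed as the cycle type of a random element of $S_n$. For a squarefree reduction, \eqref{eq:local} is the Euler factor of the standard representation of $S_n$. This representation is irreducible, nontrivial and orthogonal. So the $v$-th factor of $Q$ is
\[1+\sum_{i\le j}u_iu_j+O(|v|^{-15/14}).\]
Thus $Q$ is $\prod_{i\le j}Z_X(q^{-1}z_iz_j)$ times a uniformly convergent product, whose factors are positive at $z=(1,\dots,1)$. The claim follows.
\end{proof}

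The next result is a version of Poonen's sieve \cite{Poo} with an error term.

\begin{lemma}\label{lm:sieve}
We have $|U(\bF_q)|\ge\frac12q^{\dim A}$. If $k=(k_1,\dots,k_r)$ and $|k|=\sum k_i\le l/6n$, then the coefficients of $z^k$ in $M_D(z)\prod z_i^\gamma$ and in $Q(z)$ differ by at most $C^lq^{-l/12n}$.
\end{lemma}
\begin{proof}
Put $e=\lfloor l/5\rfloor$. We first bound the number of those $a$ for which $C_a$ is singular over more than $e$ geometric points of $X$. Over $\overline\bF_q$, fix line bundles $\mathcal M_0$ and $\mathcal M_1$ of degrees $e+g$ and $3g$. For such an $a$, Riemann--Roch gives nonzero sections $s_0$ of $\mathcal M_0$ and $s_1$ of $\mathcal M_1$, and a regular section $s_2$, with
\[s_1\disc(a)=s_0^2s_2.\]
Conversely, this equation implies $\nu(a)\ge2(e-2g)$, which exceeds $l/3$.

After setting one coordinate of $s_0$ and one of $s_1$ equal to $1$, we have $O(l)$ equations of bounded degree. By B\'ezout's inequality and Lemma \ref{lm:disc}(3), the points $a$ in question lie on a subvariety of total degree $\le C^l$ and codimension $\ge l/6n$. Their proportion in $A(\bF_q)$ is therefore at most $C^lq^{-l/6n}$.

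For a reduced effective divisor $E$, let $1_E$ be the indicator function of the set of $a$ such that $C_a$ is singular over every point of $E$. Let $\operatorname{sgn}E$ be $-1$ raised to the number of closed points of $E$. Outside the set just considered, the indicator function of $U$ is
\[\sum_{\deg E\le e}\operatorname{sgn}E\cdot1_E.\]
If $\disc(a)\ne0$, this sum has at most $2^{n^2l}$ nonzero terms. It always has at most $Cq^e$ terms, and the proportion of $a$ with $\disc(a)=0$ is at most $nq^{-l}$, since such $f_a$ are reducible. Hence the mean absolute difference between this sum and the indicator function of $U$ is at most $C^lq^{-l/6n}$.

Expand the Euler product \eqref{eq:local}. The coefficient of $z^k$ in $\prod L_a(q^{-1/2}z_i)$ is $q^{-|k|/2}$ times a sum of at most $Cq^{|k|}$ terms $\phi(a)$. Each $\phi(a)$ is a product of local factors, is bounded by $C^{|k|}$, and depends only on $a$ modulo a divisor of degree $\le|k|$. Since $2e+|k|\le l-2g$, the mean of $\phi\,1_E$ is exactly the product of the local means whenever $\deg E\le e$.

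As $s_v\le C|v|^{-2}$, extending the sum of these products to all $E$ changes it by at most $C^lq^{-e}$. The mean of $\phi$ times the indicator function of $U$ is therefore
\[\prod_v(1-s_v)\cdot\prod_v\bE_v[\phi_v]+O(C^lq^{-l/6n}).\]
The case $\phi=1$ gives the first claim. Summing over $\phi$ gives the second, with error $C^lq^{|k|/2-l/6n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:moments}]
For a partition $\mu$ with at most $r$ parts, let $s_\mu$ be the Schur polynomial and put
\[\chi_\mu(z)=\sum_{\eta\in\{\pm1\}^r}\frac{s_\mu(z_1^{\eta_1},\dots,z_r^{\eta_r})\prod_iz_i^{-\eta_i\gamma}}{\prod_{i\le j}(1-z_i^{\eta_i}z_j^{\eta_j})}.\]
This is Weyl's character formula for $\Sp_{2r}$ and the weight $(\gamma-\mu_r,\dots,\gamma-\mu_1)$. It is an irreducible character if $\mu_1\le\gamma$, and in general it is zero or an irreducible character up to sign. So $|\chi_\mu(z)|\le C(l+|\mu|)^{r^2}$ for $|z_i|=1$.

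Write $Q^*=\sum_\mu b_\mu s_\mu$. Then $b_\mu$ is the coefficient of $z^\mu$ in $Q(z)\Pi(z)$, where
\[\Pi(z)=\prod_{i\le j}(1-z_iz_j)\prod_{i<j}(1-z_j/z_i).\]
By Lemma \ref{lm:euler} we have $|b_\mu|\le Cq^{-|\mu|/7}$. The main term of \eqref{eq:main} is the convergent series $\sum_\mu b_\mu\chi_\mu(z)$.

On the other hand $L_a(q^{-1/2}z)=\det(1-z\,\mathrm{Frob}_a\mid V)$. The dual Cauchy identity for symplectic groups (see \cite{BG}) gives
\[M_D(z)=\sum_{\mu_1\le\gamma}m_\mu\chi_\mu(z),\qquad m_\mu=\frac{(-1)^{|\mu|}}{|U(\bF_q)|}\sum_{a\in U(\bF_q)}\tr(\mathrm{Frob}_a\mid V_{\mu'}),\]
where $\mu'$ is the conjugate partition. By Weyl's formula, $m_\mu$ is the coefficient of $z^\mu$ in $M_D(z)\Pi(z)\prod z_i^\gamma$.

Put $\eps=1/6nr$. If $\mu_1<\eps l$, then $|\mu|\le l/6n$ and $\mu_1\le\gamma$, and Lemma \ref{lm:sieve} gives
\[|m_\mu-b_\mu|\le C^lq^{-l/12n}.\]
If $\eps l\le\mu_1\le\gamma$, then $\mu'$ has at least $\eps l$ rows. Let $\delta_0$ be the constant of Theorem \ref{th:van} for this $\eps$. By Poincar\'e duality, $H_c^i(U_{\overline\bF_q},V_{\mu'})=0$ for $i\ge2\dim A-\delta_0l$. The trace formula, Deligne's bound \cite{Del} and Lemmas \ref{lm:betti} and \ref{lm:sieve} now give
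\[|m_\mu|\le C^lq^{-\delta_0l/2}.\]
Adding these estimates, we obtain
\[\Bigl|M_D(z)-\sum_\mu b_\mu\chi_\mu(z)\Bigr|\le C^l\bigl(q^{-l/12n}+q^{-\delta_0l/2}+q^{-\eps l/7}\bigr).\]
Let $\delta=\frac12\min(1/12n,\ \delta_0/2,\ \eps/7)$, and increase $p_0$ so that $p_0^\delta\ge C$. This proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:central}]
By Weyl's dimension formula, $\chi_\mu(1,\dots,1)$ is a polynomial in $\gamma$ and $\mu$. Its degree in $\gamma$ is $r(r+1)/2$ and its leading coefficient is $s_\mu(1,\dots,1)/\prod_{i=1}^r(2i-1)!!$. Since the $b_\mu$ decay exponentially, we can take $R(\gamma)=\sum_\mu b_\mu\chi_\mu(1,\dots,1)$. Its leading coefficient is positive by Lemma \ref{lm:euler}.
\end{proof}

\end{document}
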